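\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\aex}{\text{\normalfont\ae}}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Absolute Lipschitz extendability beyond $\sqrt{\log n}$]{Absolute Lipschitz extendability beyond the square root of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lipschitz extension, Lipschitz-free space, projection constant}
\subjclass[2020]{Primary 54C20; Secondary 46B85 and 05C80}

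\begin{abstract}
We show that the absolute extendability constant of an $n$-point metric space can be as large as $c(\log n)^{2/3}/(\log\log n)^3$. This improves the lower bound $c\sqrt{\log n}$ of Naor and Rabani. The same bound is obtained for relative projection constants of Lipschitz-free spaces, and for the gap between the earthmover and metric relaxations of the $0$-extension problem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $X$ be a subset of a metric space $Y$. We write $\nu(X,Y)$ for the infimum of all $K$ such that every $1$-Lipschitz map from $X$ to a real Banach space has a $K$-Lipschitz extension to $Y$. The \emph{absolute extendability constants} are
\[
\aex(X):=\sup_{Y\supset X}\nu(X,Y)\qquad\text{and}\qquad \aex(n):=\sup_{|X|=n}\aex(X).
\]
Building on work of Brudnyi and Brudnyi \cite{BB}, Basso \cite[Theorem 1.4]{Basso} expressed these constants in linear terms. For finite $X$ he proved that
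\[
\aex(X)=\sup_Y\lambda\bigl(\F(X),\F(Y)\bigr).
\]
Here $Y$ runs through the finite metric spaces containing $X$, the symbol $\F$ stands for the Lipschitz-free space, and $\lambda(E,F)$ is the infimum of the norms of the projections of $F$ onto $E$. He deduced that $\aex(3)=4/3$ and $\aex(4)\geq(5+4\sqrt2)/7$.

This paper is concerned with large $n$. Johnson and Lindenstrauss \cite{JL} proved that maps from $n$ points into a Hilbert space can be extended with a loss of $C\sqrt{\log n}$, and that $\aex(n)\geq c\sqrt{\log n/\log\log n}$. Johnson, Lindenstrauss and Schechtman \cite{JLS} proved that $\aex(n)\leq C\log n$. To our knowledge, the best estimates so far have been
\begin{equation}\label{eq:known}
c\sqrt{\log n}\leq\aex(n)\leq C\frac{\log n}{\log\log n}.
\end{equation}
The upper bound is due to Lee and Naor \cite{LN}. The lower bound is due to Naor and Rabani \cite{NR}, who asked for an improvement of either side. As they explain, the Kadets--Snobar theorem prevents the linearization method of \cite{JL} from going past $\sqrt{\log n}$. Their own examples, which come from expanders, stop at the same order.

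\subsection{Main results}

We raise the exponent in the lower bound from $1/2$ to $2/3$, up to a power of $\log\log n$.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that for every $n\geq3$,
\[
\aex(n)\geq c\,\frac{(\log n)^{2/3}}{(\log\log n)^3}.
\]
\end{theorem}

In particular, the extension theorem of Johnson and Lindenstrauss does not carry over to arbitrary Banach space targets. Theorem~\ref{thm:main} does not reach the upper bound in \eqref{eq:known}, and we do not know the true order of $\aex(n)$. It follows from a more precise statement about projection constants. We denote by $\sep X$ the least distance between distinct points of $X$.

\begin{theorem}\label{thm:precise}
There is a constant $C>0$ with the following property. For every sufficiently large integer $R$ there are finite metric spaces $X\subset Y$ with
\[
|Y|=2|X|,\qquad \log|X|\leq CR^{3/2}(\log R)^3,\qquad \frac{\diam X}{\sep X}\leq\frac{11R}{\log R}
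\]
and
\[
\nu(X,Y)=\lambda\bigl(\F(X),\F(Y)\bigr)\geq\frac{R}{150\log R}.
\]
\end{theorem}

Thus these spaces attain, up to a constant factor, the general bound $\aex(X)\leq2\diam X/\sep X$ from \cite{JLS}; see also \cite[Proposition 1.7]{Basso}.

As in \cite{CKR,NR}, the points of $X$ are attached to a graph by pendant edges. Our graph is a tower of random matchings whose edge lengths grow with the level. Constructions of this kind were used for the $0$-extension problem by Schwartz and Tur \cite{ST}, and by Chen and Zhu \cite{CZ}. In that problem an extension has to take its values in $X$. Their results give no lower bound on $\aex(n)$, because in a Banach space one may also average over the fibres of the tower. The main point of our construction is to make such averaging expensive.

Here is the idea. Each level carries $k$ registers, and each register has a height between $0$ and $U$ and a value. Along an edge, all heights change by pseudo-random signs and the registers at height $0$ are rewritten. The rule for rewriting is selected by the previous level, but the only values of that level which it sees are those at the top. Heights move diffusively. Hence, if $U\approx\sqrt R\log R$, few values travel from the bottom to the top in $R$ steps. A short path then has only $R^{O(R)}$ ways to act on a given level, however many lower levels there are. This is enough to control $O(R)$ registers. If $k$ is a large multiple of $RU$, a single edge moves more registers than that across each height. As a result, a point $x$ cannot imitate the moves of a point $y$ along short paths, and this yields test functions which bound every linear extension operator from below. The exponent $2/3$ comes from $RU\approx R^{3/2}\log R$.

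\subsection{Applications}

Let $(X,d)$ be a metric space contained in a finite set $Y$, and let $w$ be non-negative weights on the pairs of points of $Y$. The $0$-extension problem asks for the minimum $\mathrm{OPT}$ of $\sum w_{uv}\,d(f(u),f(v))$ over all retractions $f\colon Y\to X$. It has two standard relaxations.
\begin{itemize}
\item $\mathrm{MET}$ is the minimum of $\sum w_{uv}\,d'(u,v)$ over all semimetrics $d'$ on $Y$ that extend $d$.
\item $\mathrm{EM}$ is the minimum of $\sum w_{uv}\|\mu(u)-\mu(v)\|_{\F(X)}$ over all maps $\mu$ from $Y$ to the convex hull of $X$ in $\F(X)$ that fix $X$.
\end{itemize}
With $n=|X|$, the ratio $\mathrm{OPT}/\mathrm{MET}$ can be of order $(\log n)^{2/3}$ by \cite{ST}, and $\mathrm{OPT}/\mathrm{EM}$ can be of order $(\log n)^{1-\varepsilon}$ by \cite{CZ}. Our examples bound the remaining ratio.

\begin{proposition}\label{prop:relax}
There is a constant $c>0$ such that for every $n\geq3$ some instance with $|X|=n$ satisfies
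\[
\mathrm{MET}\leq1\qquad\text{and}\qquad\mathrm{EM}\geq c\,\frac{(\log n)^{2/3}}{(\log\log n)^3}.
\]
\end{proposition}

\section{Preliminaries}

\subsection{Lipschitz-free spaces}

Let $X\subset Y$ be finite metric spaces with a basepoint $p\in X$. The space $\Lip_0(X)$ consists of the real functions on $X$ that vanish at $p$, normed by the Lipschitz constant. Its dual is $\F(X)$, and evaluation gives an isometric embedding $\delta\colon X\to\F(X)$. A \emph{linear extension operator} is a linear map $T\colon\Lip_0(X)\to\Lip_0(Y)$ with $Tg|_X=g$ for all $g$.

\begin{lemma}[{\cite[Lemma 3.1]{Basso}}]\label{lem:linear}
The following four quantities are equal: $\nu(X,Y)$, $\lambda(\F(X),\F(Y))$, the least Lipschitz constant of an extension $Y\to\F(X)$ of $\delta$, and the least norm of a linear extension operator.
\end{lemma}

We let $T$ act on all functions $g\colon X\to\mathbb R$ by $Tg:=g(p)+T(g-g(p))$. Then $Tg$ extends $g$, depends linearly on $g$, and satisfies $\Lip(Tg)\leq\|T\|\Lip(g)$.

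\subsection{Graphs and probability}

Logarithms are natural unless a base is shown, and $[k]:=\{1,\dots,k\}$. We use three standard facts.
\begin{itemize}
\item For all integers $D,g\geq3$ there is a simple $D$-regular graph of girth at least $g$ with at most $D^g$ vertices (Erd\H os and Sachs \cite{ES}).
\item A sum of at most $t$ independent uniform signs is at least $a>0$ with probability at most $e^{-a^2/(2t)}$ (Hoeffding's inequality).
\item Suppose that each of $M$ independent events has probability at most $\alpha$, where $M\alpha\leq1$. Then, by a union bound, for every $J>0$,
\begin{equation}\label{eq:tail}
\mathbb P(\text{at least $J$ of the events occur})\leq(M\alpha)^J.
\end{equation}
\end{itemize}

\section{Construction of the spaces}

From now on $R$ is a sufficiently large integer, and
\begin{gather*}
U:=\lceil100\sqrt R\log R\rceil+1,\qquad k:=40RU,\qquad D:=q:=R^{10},\\
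m:=\lceil\log_2(R/\log R)\rceil,\qquad V_j:=2^jR/10.
\end{gather*}
In particular, $k\leq R^2$ and $\log R\leq m\leq\frac32\log R$.

\subsection{The base graph}

Fix a $D$-regular graph $\Omega$ of girth greater than $R$ with at most $D^{R+1}$ vertices. To each oriented edge of $\Omega$ we assign a vector $\sigma(w,w')\in\{-1,1\}^k$, with $\sigma(w',w)=-\sigma(w,w')$. Let $B$ be the $D$-regular graph on $\Omega\times(\mathbb Z/2U\mathbb Z)^k$ in which $(w,v)$ is adjacent to $(w',v+\sigma(w,w'))$ for every neighbour $w'$ of $w$.

For $b=(w,v)$ and $i\in[k]$, the \emph{height} $h_i(b)\in\{0,\dots,U\}$ is the distance from $v_i$ to $0$ on the cycle $\mathbb Z/2U\mathbb Z$. Along an edge of $B$ every height changes by $\pm1$. The indices at the bottom and at the top form the sets
\[
G(b):=\{i:h_i(b)=0\}\qquad\text{and}\qquad H(b):=\{i:h_i(b)\geq U-1\}.
\]
For an edge $\{b,b'\}$ we put $A(b,b'):=G(b)\cup G(b')$.

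A \emph{crossing} of a walk $b_0,\dots,b_t$ in $B$ is an index $i$ together with a time interval $[s,s']$ such that $i\in G(b_s)$, $i\in H(b_{s'})$, and $i\notin G(b_l)\cup H(b_l)$ for $s<l<s'$. Different crossings with the same index have disjoint intervals.

\begin{lemma}\label{lem:base}
The signs $\sigma$ can be chosen so that the following holds.
\begin{enumerate}
\item[(B1)] Every walk in $B$ with at most $R$ steps has at most $R$ crossings.
\item[(B2)] For every $b\in B$ and $N\subset[k]$, all but at most $R^2$ neighbours $b'$ of $b$ satisfy
\begin{equation}\label{eq:drift}
\sum_{i\in N}\bigl(h_i(b')-h_i(b)\bigr)\geq|N\cap G(b)|-|N\cap H(b)\cap H(b')|-R.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the signs uniformly and independently, subject to antisymmetry. We show that each property holds with probability tending to $1$ as $R\to\infty$.

Consider a walk in $\Omega$ with $t$ steps, where $1\leq t\leq R$. Call $i$ \emph{fast} if the sum of $\sigma_i$ over some subwalk has absolute value at least $U-1$. By the girth assumption, the edges of the walk form a tree. Hence each such sum reduces to a sum of at most $t$ independent signs, and $i$ is fast with probability at most
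\[
2t^2e^{-(U-1)^2/(2t)}\leq k^{-1}e^{-(U-1)^2/(4t)}.
\]
These events are independent for different $i$. By \eqref{eq:tail}, the probability that at least $t/(100\log R)$ indices are fast is at most
\[
e^{-(U-1)^2/(400\log R)}\leq R^{-25R}.
\]
There are at most $R^{21R}$ walks to consider. So we may assume that for $1\leq t\leq R$ every walk with $t$ steps has fewer than $t/(100\log R)$ fast indices.

Now take a walk in $B$ with at most $R$ steps, and let $\tau<2R$ be a power of two. A crossing with duration in $(\tau/2,\tau]$ lies in one of the time windows $[l\tau,(l+2)\tau]$, $0\leq l\leq R/\tau$. Its index is fast for the projection to $\Omega$ of the part of the walk in this window. There are at most $3R/\tau$ windows, and an index has at most four such crossings in each. The number of these crossings is therefore at most
\[
\frac{3R}{\tau}\cdot4\cdot\frac{2\tau}{100\log R}\leq\frac{R}{4\log R}.
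\]
There are at most $2\log R$ values of $\tau$, and (B1) follows.

For (B2), fix $b$ and $N$. An index of height $0$ contributes $1$ to the sum in \eqref{eq:drift}. An index of height $U$ contributes $-1$ and belongs to $H(b)\cap H(b')$. The other indices contribute independent uniform signs. So \eqref{eq:drift} fails with probability at most $e^{-R^2/(2k)}\leq1/(eD)$, independently for the $D$ edges at $b$. By \eqref{eq:tail}, it fails for more than $R^2$ of them with probability at most $e^{-R^2}$. Since the number of pairs $(b,N)$ is $|\Omega|(4U)^k=e^{o(R^2)}$, a union bound finishes the proof.
\end{proof}

We fix such a choice of signs.

\subsection{The spaces $X$ and $Y$}

A \emph{state} is an element $u=(b,z)$ of $S:=B\times[q]^k$. We call $b$ its \emph{base} and $z_1,\dots,z_k$ its \emph{values}. Its \emph{label} is
\[
\theta(u):=\bigl(b,(z_i)_{i\in H(b)}\bigr).
\]
For two states, $N(u,u')\subset[k]$ denotes the set of indices at which their values differ.

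Let $X:=S^m$. For $x=(x_1,\dots,x_m)\in X$ and $j\in[m]$ put $\theta_j(x):=\theta(x_j)$. Let $\theta_0(x)$ be one fixed label, the same for all $x$. We have
\begin{equation}\label{eq:size}
\log|X|=m\bigl(\log|\Omega|+k\log(2Uq)\bigr)\leq CR^{3/2}(\log R)^3.
\end{equation}

For every $j\in[m]$, every label $a$ and every edge $\{b,b'\}$ of $B$, we take a perfect matching $M_j(a,\{b,b'\})$ between the states with base $b$ and the states with base $b'$. We require that
\begin{equation}\label{eq:admissible}
N(u,u')\subset A(b,b')\qquad\text{whenever $u$ and $u'$ are matched.}
\end{equation}
The matchings will be specified in Lemma~\ref{lem:matchings}.

Join $x,x'\in X$ by a \emph{$j$-edge with label $a$} if they differ only in the $j$th coordinate, $a=\theta_{j-1}(x)=\theta_{j-1}(x')$, and $x_j,x_j'$ are matched in one of the matchings $M_j(a,\cdot)$. The $j$-edges form a $D$-regular graph on $X$. We give each $j$-edge the length $2^j$. A \emph{path} is a sequence of consecutive edges of any levels, and its length is the sum of their lengths.

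Let $\rho(x,y)$ be the minimum of $2^mR$ and the path distance from $x$ to $y$, which may be infinite. Put $r:=R/10$. Let $Y$ be the disjoint union of $X$ and a copy $\{\hat x:x\in X\}$ of $X$, with the metric
\[
d(\hat x,\hat y):=\rho(x,y),\qquad d(x,\hat y):=\rho(x,y)+r,\qquad d(x,y):=\rho(x,y)+2r\quad(x\neq y).
\]
We equip $X$ with the restriction of $d$. Then
\begin{equation}\label{eq:aspect}
\sep X\geq2r=V_1\qquad\text{and}\qquad\frac{\diam X}{\sep X}\leq5\cdot2^m+1\leq\frac{11R}{\log R}.
\end{equation}

\subsection{Itineraries}

An \emph{itinerary} from a state $u$ is a sequence $(a_l,b_{l-1},b_l)_{l=1}^t$, possibly empty, in which the $a_l$ are labels and $b_0,\dots,b_t$ is a walk in $B$ starting at the base of $u$. The $j$-edges of a path from $x$ determine an itinerary from $x_j$, which we call the \emph{$j$-itinerary} of the path. It is essential that the bound in the next lemma does not grow with $j$.

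\begin{lemma}\label{lem:itineraries}
For every $j\in[m]$ and $x\in X$ there is a set $\I_j(x)$ of at most $R^{14R}$ itineraries from $x_j$, each with at most $R/10$ terms, with the following properties. It does not depend on the matchings. If a path from $x$ has length at most $V_j$, then every subsequence of its $j$-itinerary which is itself an itinerary from $x_j$ belongs to $\I_j(x)$.
\end{lemma}

\begin{proof}
Let $j\geq2$. Such a path has at most $R/10$ edges of level $j$ and at most $R/5$ edges of level $j-1$. Record the following data:
\begin{itemize}
\item the walks in $B$ traced by the coordinates $j-1$ and $j$;
\item the order in which the steps of these two walks are interleaved;
\item for each crossing $(i,[s,s'])$ of the walk of coordinate $j-1$, the $i$th value of that coordinate at time $s'$.
\end{itemize}
By \eqref{eq:admissible}, the $i$th value can change only along an edge of $B$ at one of whose ends $i$ has height $0$. So whenever $i$ is at the top in coordinate $j-1$, its value is the one recorded for its latest crossing, or its initial value if there has been none. Hence $x$ and the data determine $\theta_{j-1}$ along the whole path, and therefore the $j$-itinerary.

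By (B1), at most $R$ values are recorded. Including the choice of a subsequence, the number of possibilities is at most
\[
2D^{R/5}\cdot2D^{R/10}\cdot2^R\cdot q^R\cdot2^R\leq R^{14R}.
\]
Let $\I_j(x)$ consist of all itineraries from $x_j$ that can be described in this way. For $j=1$ the label is constant, and it suffices to record the walk of the first coordinate and the subsequence.
\end{proof}

Every itinerary $(a_l,b_{l-1},b_l)_{l=1}^t$ in $\I_j(x)$ determines states $u_0=x_j,u_1,\dots,u_t$, where $u_l$ is the partner of $u_{l-1}$ in $M_j(a_l,\{b_{l-1},b_l\})$. We call this labelled sequence a \emph{$j$-trail from $x$}. Its $l$th \emph{step} is the pair $(a_l,\{u_{l-1},u_l\})$. The trail is \emph{simple} if its states are distinct. For $0\leq s\leq s'\leq t$ we write
\[
W_{s,s'}:=\bigcup_{s<l\leq s'}A(b_{l-1},b_l)
\]
for the set of indices that are rewritten between times $s$ and $s'$.

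\section{Generic neighbours}

For random matchings, a rewritten value seldom agrees with a prescribed one. The following lemma makes this precise. A few trails may behave exceptionally, and the set $K_j(x,y)$ accounts for them.

\begin{lemma}\label{lem:matchings}
The matchings can be chosen so that the following holds for all $j\in[m]$ and $x,y\in X$.
\begin{enumerate}
\item[(M1)] There is a set $K_j(x,y)$ of at most $R^2$ states, containing $x_j$, with this property. If $u_0,\dots,u_t$ is a simple $j$-trail from $x$, $0\leq s\leq t$, and $u_{s+1},\dots,u_t\notin K_j(x,y)$, then
\[
|W_{s,t}\setminus N(u_t,y_j)|<2R.
\]
\item[(M2)] All but at most $R$ of the $j$-neighbours $y'$ of $y$ have this property. If $b,b'$ are the bases of $y_j,y_j'$, then
\begin{equation}\label{eq:fresh}
|A(b,b')\setminus N(u,y_j')|<2R
\end{equation}
for the last state $u$ of every $j$-trail from $x$ that does not use the label $\theta_{j-1}(y)$.
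\end{enumerate}
\end{lemma}

\begin{proof}
Choose the matchings independently and uniformly, subject to \eqref{eq:admissible}. Fix $j,x,y$. We show that each property fails with probability at most $R^{-R^2}$. In view of \eqref{eq:size}, the lemma then follows by a union bound.

We use the following consequence of \eqref{eq:tail}. Among at most $k$ independent uniform elements of $[q]$, at least $2R$ take prescribed values with probability at most
\begin{equation}\label{eq:agree}
(k/q)^{2R}\leq R^{-16R}.
\end{equation}

We begin with (M2). Condition on all matchings of level $j$ whose label is not $\theta_{j-1}(y)$. This determines the states $u$ in question, and there are at most $R^{14R}$ of them. The $D$ neighbours $y'$ are given by $D$ distinct matchings with label $\theta_{j-1}(y)$, and the values of $y_j'$ on $A(b,b')$ are independent and uniform. By \eqref{eq:agree}, each neighbour fails with probability at most $R^{-2R}$, independently of the others. So more than $R$ neighbours fail with probability at most $(DR^{-2R})^R\leq R^{-R^2}$.

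We turn to (M1). Let $I\in\I_j(x)$ have $t$ terms and let $0\leq s<t$. Call $(I,s)$ \emph{bad} if the trail of $I$ is simple and $|W_{s,t}\setminus N(u_t,y_j)|\geq2R$. The \emph{tail} of $(I,s)$ consists of the steps $s+1,\dots,t$ of the trail. Call a sequence of bad pairs \emph{separated} if no step in the tail of a term occurs in the trail of an earlier term.

Suppose that there is no separated sequence with $R$ terms. Take a separated sequence that cannot be prolonged, and let $K_j(x,y)$ consist of $x_j$ and all states on its trails. Then $|K_j(x,y)|\leq R^2$. The tail of any bad pair shares a step with one of these trails, so one of its states $u_{s+1},\dots,u_t$ lies in $K_j(x,y)$. This gives (M1).

It remains to bound the probability that a separated sequence with $R$ terms exists. Fix a sequence of $R$ pairs $(I,s)$. Follow their trails one after another, revealing the matched pairs of states as they are needed. At most $R^2$ such pairs are revealed in total. A matching over an edge $\{b,b'\}$ consists of independent uniform bijections between sets of size $q^{|A(b,b')|}$. Hence, given everything revealed so far, a specified pair that has not been revealed belongs to this matching with probability at most $2q^{-|A(b,b')|}$. Here we use $q\geq2R^2$; the bound is trivial if $A(b,b')$ is empty.

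Now condition on everything revealed before the tail of a given term. For the sequence to be separated, every step of this tail must be new when it is reached, because the trail is simple and the tail avoids the earlier trails. Each such outcome of the tail has conditional probability at most
\[
2^R\prod_{s<l\leq t}q^{-|A(b_{l-1},b_l)|}.
\]
The product is the probability of the same outcome in the process which, at step $l$, resamples the values on $A(b_{l-1},b_l)$ independently and uniformly. In that process the final values on $W_{s,t}$ are independent and uniform. By \eqref{eq:agree}, the term is bad and has only new steps in its tail with conditional probability at most $2^RR^{-16R}$. Therefore a separated sequence with $R$ terms exists with probability at most
\[
\bigl(R\cdot R^{14R}\cdot2^RR^{-16R}\bigr)^R\leq R^{-R^2}.\qedhere
\]
\end{proof}

We fix such matchings and such sets $K_j(x,y)$. This completes the definition of $X$ and $Y$.

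\begin{definition}
Let $y'$ be a $j$-neighbour of $y$, and let $b,b'$ be the bases of $y_j,y_j'$. We say that $y'$ is \emph{generic for $(x,y)$} if it has the property in (M2), and \eqref{eq:drift} holds with $N=N(u,y_j)$ for every $u\in K_j(x,y)$.
\end{definition}

By (B2), (M1) and (M2), for all $j,x,y$ the proportion of $j$-neighbours of $y$ that are not generic for $(x,y)$ is at most
\begin{equation}\label{eq:generic}
(R+R^4)/D\leq R^{-5}.
\end{equation}

Let $\ell_j(x,y)\in[0,\infty]$ be the path distance from $x$ to the set $\{x^*\in X:\theta_j(x^*)=\theta_j(y)\}$. The next proposition is the central step of the proof.

\begin{proposition}\label{prop:key}
Let $y,y'$ be $j$-neighbours, and let $b,b'$ be the bases of $y_j,y_j'$. Let $x,x'\in X$ be such that $y'$ is generic for $(x,y)$ and $y$ is generic for $(x',y')$. Suppose that
\[
|G(b)|>16R\qquad\text{and}\qquad\ell_j(x,y)\leq4V_j.
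\]
Then every path from $x$ to $x'$ of length at most $V_j$ contains a $j$-edge with label $\theta_{j-1}(y)$.
\end{proposition}

\begin{proof}
Suppose that $\gamma$ is such a path without such an edge. Follow its $j$th coordinate and erase loops. By Lemma~\ref{lem:itineraries}, this gives a simple $j$-trail $u_0=x_j,\dots,u_t=x_j'$ from $x$. Applying the lemma to the reverse of $\gamma$, we see that $u_t,\dots,u_0$ is a simple $j$-trail from $x'$. All initial parts of these two trails are trails as well, and none of them uses the label $\theta_{j-1}(y)=\theta_{j-1}(y')$.

Let $s$ be the last index with $u_s\in K_j(x,y)$, and let $s'$ be the first index with $s'\geq s$ and $u_{s'}\in K_j(x',y')$. Both exist, since $u_0\in K_j(x,y)$ and $u_t\in K_j(x',y')$. Put
\[
N:=N(u_s,y_j),\qquad N':=N(u_{s'},y_j'),\qquad A:=A(b,b'),\qquad Z:=A\cup W_{s,s'}.
\]

First, we show that $N$ and $N'$ almost coincide. The states $u_{s+1},\dots,u_{s'}$ lie outside $K_j(x,y)$. By (M1), fewer than $2R$ indices of $W_{s,s'}$ lie outside $N(u_{s'},y_j)$. As $y_j$ and $y_j'$ have the same values outside $A$, fewer than $2R$ indices of $Z\setminus A$ lie outside $N'$. By \eqref{eq:fresh}, fewer than $2R$ indices of $A$ lie outside $N'$. The same reasoning applies to $(x',y')$ and the reversed trail, because $u_{s'-1},\dots,u_s$ lie outside $K_j(x',y')$. Thus
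\begin{equation}\label{eq:Z}
|Z\setminus N'|\leq4R\qquad\text{and}\qquad|Z\setminus N|\leq4R.
\end{equation}
Outside $Z$, the states $u_s,u_{s'}$ have the same values, and so do $y_j,y_j'$. Hence $N\setminus Z=N'\setminus Z$, and
\begin{equation}\label{eq:symdiff}
|N\triangle N'|\leq8R.
\end{equation}

Next, we show that these sets contain few indices at the top. Choose $x^*$ with $\theta_j(x^*)=\theta_j(y)$ and a path from $x^*$ to $x$ of length at most $4V_j$, and continue this path by $\gamma$. The $j$th coordinate of the combined path starts at a state with base $b$, makes at most $R/2$ steps, and visits $u_s$ and $u_{s'}$.

Let $i\in H(b)\cap H(b')$. Then $x^*_j$, $y_j$ and $y_j'$ have the same $i$th value. If moreover $i\in N\cup N'$, then the $i$th value changes along the combined path. So $i$ starts at the top and later has height $0$, which means that the reversed walk in $B$ has a crossing with index $i$. By (B1),
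\begin{equation}\label{eq:top}
|(N\cup N')\cap H(b)\cap H(b')|\leq R.
\end{equation}

Finally, put $\Delta_i:=h_i(b')-h_i(b)\in\{-1,1\}$. Since $u_s\in K_j(x,y)$ and $u_{s'}\in K_j(x',y')$, inequality \eqref{eq:drift} holds for $N$ along the edge from $b$ to $b'$, and for $N'$ along the reversed edge. Together with \eqref{eq:top}, this gives
\[
\sum_{i\in N}\Delta_i\geq|N\cap G(b)|-2R\qquad\text{and}\qquad-\sum_{i\in N'}\Delta_i\geq-2R.
\]
By \eqref{eq:symdiff}, the two left-hand sides add up to at most $8R$. Hence $|N\cap G(b)|\leq12R$. But $G(b)\subset Z$, so \eqref{eq:Z} yields $|G(b)|\leq16R$, a contradiction.
\end{proof}

\section{Lower bounds for linear extension operators}

We now turn Proposition~\ref{prop:key} into a family of test functions and prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
By \eqref{eq:size}, \eqref{eq:aspect} and Lemma~\ref{lem:linear}, it suffices to show that every linear extension operator $T$ for $X\subset Y$ has norm greater than $R/(100m)$. Suppose instead that $L:=\|T\|\leq R/(100m)$. For $g\colon X\to\mathbb R$ and $y\in X$ we have
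\begin{equation}\label{eq:T}
|Tg(\hat y)-g(y)|\leq Lr\Lip(g)\qquad\text{and}\qquad|Tg(\hat y)|\leq(L+1)\|g\|_\infty.
\end{equation}
The second estimate follows from the first, because $\sep X\geq2r$.

Call $y\in X$ \emph{good} if $|G(b)|>16R$ for the base $b$ of each of its coordinates. For a uniformly random $y$, each of these numbers is binomial with mean $k/(2U)=20R$. By Chebyshev's inequality, $y$ is good with probability at least $1-2m/R$.

\smallskip
\emph{Step 1: a decomposition according to the levels.}
Let $\varphi\colon[0,\infty]\to[0,1]$ be equal to $1$ on $[0,2]$, equal to $0$ on $[4,\infty]$, and affine on $[2,4]$. For good $y$ define functions on $X$ by $\chi_0^y:=0$ and
\[
\chi_j^y(x):=\varphi\bigl(\ell_j(x,y)/V_j\bigr),\qquad\eta_j^y:=(1-\chi_{j-1}^y)\prod_{i=j}^m\chi_i^y\qquad(j\in[m]).
\]
If $y$ is not good, let all these functions be zero. Since $2^mR\geq2V_j$, we have $\Lip(\chi_j^y)\leq1/(2V_j)$. Summing a geometric series gives $\Lip(\eta_j^y)\leq2/V_j$.

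The sum $\sum_j\eta_j^y$ telescopes to $\chi_m^y$, and $\chi_m^y(y)=1$ for good $y$. Write $\E_y$ for the average over $y\in X$. By \eqref{eq:T},
\begin{equation}\label{eq:lower}
\sum_{j=1}^m\E_y\,T\eta_j^y(\hat y)\geq\Bigl(1-\frac{2m}{R}\Bigr)\Bigl(1-\frac{L}{2^{m+1}}\Bigr)\geq\frac12.
\end{equation}

\smallskip
\emph{Step 2: test functions for the edges.}
Fix $j$. For an ordered pair $(y,y')$ of $j$-neighbours put
\[
O_{y,y'}:=\{x'\in X:\text{$y$ is generic for $(x',y')$}\}
\]
and
\[
g_{y,y'}(x):=\eta_j^y(x)\min\Bigl\{1,\frac{d(x,O_{y,y'})}{V_j}\Bigr\},
\]
where the distance to the empty set is infinite. Then $0\leq g_{y,y'}\leq\eta_j^y\leq1$ and $\Lip(g_{y,y'})\leq3/V_j$.

We claim that $g_{y,y'}(x)=\eta_j^y(x)$ whenever $y'$ is generic for $(x,y)$. We may assume that $\eta_j^y(x)>0$. Then $y$ is good and $\ell_j(x,y)\leq4V_j$, so Proposition~\ref{prop:key} applies to every $x'\in O_{y,y'}$.
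\begin{itemize}
\item If $j=1$, we use that the trivial path has no edges. Thus $x'\neq x$, and $d(x,x')\geq V_1$ by \eqref{eq:aspect}.
\item If $j\geq2$, then $\chi_{j-1}^y(x)<1$, so $\ell_{j-1}(x,y)>2V_{j-1}=V_j$. Hence no path from $x$ of length at most $V_j$ contains a $j$-edge with label $\theta_{j-1}(y)$. By Proposition~\ref{prop:key}, no such path ends at $x'$, and so $d(x,x')\geq V_j$.
\end{itemize}
This proves the claim.

On the other hand, $g_{y,y'}(x)=0$ whenever $y$ is generic for $(x,y')$. Write $\sim$ for adjacency along $j$-edges. By \eqref{eq:generic}, for every $y$ and every $y'$, respectively,
\begin{equation}\label{eq:averages}
\Bigl\|\eta_j^y-\frac1D\sum_{y'\sim y}g_{y,y'}\Bigr\|_\infty\leq R^{-5}\qquad\text{and}\qquad\Bigl\|\frac1D\sum_{y\sim y'}g_{y,y'}\Bigr\|_\infty\leq R^{-5}.
\end{equation}

\smallskip
\emph{Step 3: averaging.}
Let $\E_{y,y'}$ denote the average over all ordered pairs of $j$-neighbours. As the $j$-edges form a regular graph, both $y$ and $y'$ are uniformly distributed. By the linearity of $T$, \eqref{eq:T} and \eqref{eq:averages},
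\begin{align*}
\E_y\,T\eta_j^y(\hat y)&\leq\E_{y,y'}\bigl[Tg_{y,y'}(\hat y)-Tg_{y,y'}(\hat y')\bigr]+2(L+1)R^{-5}\\
&\leq L\cdot\frac{3}{V_j}\cdot2^j+2(L+1)R^{-5}=\frac{30L}{R}+2(L+1)R^{-5}.
\end{align*}
Summing over $j$, we find that the left-hand side of \eqref{eq:lower} is at most $\frac3{10}+2mR^{-4}<\frac12$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\aex(n)\geq1$, we may assume that $n$ is large. Put
\[
R:=\bigl\lfloor c'(\log n)^{2/3}/(\log\log n)^2\bigr\rfloor.
\]
If $c'>0$ is small enough, then the spaces of Theorem~\ref{thm:precise} satisfy $|X|\leq n$ and
\begin{equation}\label{eq:final}
\nu(X,Y)\geq c\,\frac{(\log n)^{2/3}}{(\log\log n)^3}.
\end{equation}
Add $n-|X|$ new points to both $X$ and $Y$, each at distance $\diam Y$ from all other points. A Lipschitz map on $X$ extends to the new points with the same constant, by sending them to one of its values. Hence $\nu(X,Y)$ does not decrease, and \eqref{eq:final} holds for a pair of finite spaces with $|X|=n$.
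\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relax}]
Take finite spaces $X\subset Y$ with $|X|=n$ that satisfy \eqref{eq:final}. The maps $\mu$ in the definition of $\mathrm{EM}$ form a compact convex set. By Lemma~\ref{lem:linear}, each of them has Lipschitz constant at least $\nu(X,Y)$. The minimax theorem therefore gives a probability vector $(p_{uv})$ on the pairs of distinct points of $Y$ such that
\[
\sum p_{uv}\frac{\|\mu(u)-\mu(v)\|_{\F(X)}}{d(u,v)}\geq\nu(X,Y)
\]
for all these $\mu$. For the weights $w_{uv}:=p_{uv}/d(u,v)$ we obtain $\mathrm{EM}\geq\nu(X,Y)$. The metric of $Y$ shows that $\mathrm{MET}\leq1$.
\end{proof}

\end{document}
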